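\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\tv}{\widetilde v}
\newcommand{\tu}{\widetilde u}
\newcommand{\tp}{\widetilde p}
\newcommand{\hv}{\hat v}
\newcommand{\hh}{\hat h}
\newcommand{\hs}{\hat s}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}

\title[Large shocks and large data in the half space]{Global stability of viscous shocks of arbitrary strength for the inflow and impermeable wall problems of the barotropic Navier--Stokes equations}
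\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the barotropic Navier--Stokes equations with constant viscosity on a half-line, under the inflow or the impermeable wall boundary condition, when the prescribed states are joined by an outgoing shock. We prove that every solution with $H^1$ initial data and positive density converges in $H^1$ to the viscous shock, up to a shift of size $o(\sqrt t)$. The adiabatic exponent $\gamma>1$, the shock strength, the size of the data and the inflow speed are arbitrary, and the shock need not start far from the boundary. For the wall and for subsonic inflow, we also prove that the shift converges to an explicit constant whenever the initial perturbation has a convergent integral. This removes all smallness assumptions from the theorems of Huang, Kang, Kim and Lee, and from the single-shock theorems of Matsumura--Mei and Huang--Matsumura--Shi.
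\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A viscous barotropic gas in a half-line is governed by
\[
\rho_t+(\rho u)_x=0,\qquad (\rho u)_t+(\rho u^2+\rho^\gamma)_x=u_{xx},\qquad t>0,\ x>0,
\]
where $\gamma>1$. We prescribe a velocity $u_-\ge0$ at the boundary and a constant state at infinity. In the Lagrangian mass coordinate, again called $x$, the specific volume $v=1/\rho$ and the velocity satisfy
\begin{equation}\label{NS}
v_t-u_x=0,\qquad u_t+p(v)_x=\Big(\frac{u_x}{v}\Big)_x,\qquad x\in I_t:=(\sigma_-t,\infty).
\end{equation}
Here $p(v)=v^{-\gamma}$, $\sigma_-=-u_-/v_-\le0$, and $(v,u)\to(v_+,u_+)$ as $x\to\infty$. We treat two boundary conditions.

\smallskip
\noindent$\bullet$ (Impermeable wall problem): $u_-=0$ and
\begin{equation}\label{wall}
u(t,0)=0.
\end{equation}
\noindent$\bullet$ (Inflow problem): $u_->0$ and
\begin{equation}\label{inflow}
(v,u)(t,\sigma_-t)=(v_-,u_-).
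\end{equation}
Throughout, the end states are joined by a 2-shock. With $p_\pm=p(v_\pm)$, this means
\begin{equation}\label{RH}
\delta:=v_+-v_->0,\qquad u_--u_+=\sigma\delta,\qquad p_--p_+=\sigma^2\delta,\qquad \sigma>0.
\end{equation}
For the wall, any $v_+>0$ and $u_+<0$ determine $v_->0$ and $\sigma$ through \eqref{RH}. The viscous shock $(\tv,\tu)(x-\sigma t)$ is the traveling wave of \eqref{NS} on $\R$ with limits $(v_\pm,u_\pm)$. We fix its translate by
\begin{equation}\label{norm}
\int_{-\infty}^0(\tv-v_-)\,dz=\int_0^\infty(v_+-\tv)\,dz .
\end{equation}
We write $\lambda(v)=\sqrt{-p'(v)}$ and $\lambda_\pm=\lambda(v_\pm)$, so that $\lambda_+<\sigma<\lambda_-$.

\subsection{Literature review}
The expected asymptotic states on the half-line were classified by Matsumura \cite{M01}. Stability of the outgoing shock was proved by Matsumura--Mei \cite{MM99} for the wall and by Huang--Matsumura--Shi \cite{HMS03} for the inflow problem, for perturbations with small anti-derivatives. In that framework, Chang \cite{C21} treated strong shocks at a wall, and Bian--Fan--He--Zhao \cite{BFHZ} allowed a class of inflow data with large density oscillation. Huang--Kang--Kim--Lee \cite{HKKL} dispensed with anti-derivatives by the method of $a$-contraction with shifts \cite{KV21}. Their theorems concern a weak shock that starts far from the boundary, a small $H^1$ perturbation and, for inflow, a subsonic boundary state. See \cite{HKKKO} for an extension to small perturbations of composite waves.

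More is known on the whole line. Strong shocks are stable under small perturbations of zero mass \cite{VY,HH}. For constant viscosity, Zhang--Zhao \cite{ZZ} allow large $H^1$ perturbations if the shock is weak relative to the data. Wu--Yuan \cite{WY} allow any shock if the relative energy is small, and they determine the shift asymptotically. For viscosity proportional to $\rho^k$ with $0<k\le\gamma$, Mei--Yuan \cite{MY} found a Lyapunov functional valid for all strengths and all perturbations, and proved that global solutions converge to a moving translate of the shock. To our knowledge, no result for the inflow problem covers general large data.

\subsection{Main results}
A strong solution on $[0,T]$ has $(v-v_+,u-u_+)\in C([0,T];H^1(I_t))$, $u_x\in L^2(0,T;H^1(I_t))$ and $\inf v>0$. Here $I_t$ is identified with $\R_+$ by translation.

\begin{theorem}[Global stability]\label{thm1}
Let $\gamma>1$ and $u_-\ge0$, and assume \eqref{RH}. Let $(v_0,u_0)$ be any initial data that satisfy the boundary condition at $x=0$ and
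\[
(v_0-v_+,u_0-u_+)\in H^1(\R_+),\qquad \inf v_0>0 .
\]
Then \eqref{NS}, with \eqref{wall} if $u_-=0$ and with \eqref{inflow} if $u_->0$, has a unique global strong solution, and $C^{-1}\le v\le C$ for all time. There is a shift $X\in C^1([0,\infty))$ such that
\[
W=(\phi,\psi):=(v,u)(t,x)-(\tv,\tu)(x-\sigma t-X(t))
\]
satisfies
\begin{equation}\label{main1}
\int_0^\infty\Big(|\dot X|^2+\|W_x\|_{L^2(I_t)}^2+\|\psi_{xx}\|_{L^2(I_t)}^2\Big)dt<\infty,
\qquad
\lim_{t\to\infty}\Big(\|W(t)\|_{H^1(I_t)}+|\dot X(t)|\Big)=0 .
\end{equation}
In particular, $W(t)\to0$ uniformly in space and $X(t)=o(\sqrt t)$.
\end{theorem}

\begin{theorem}[Position of the shock]\label{thm2}
In Theorem \ref{thm1}, suppose that $u_-<v_-\lambda_-$, that is, the boundary is a wall or the inflow is subsonic. Suppose also that the improper integrals $\int_0^\infty(v_0-v_+)\,dx$ and $\int_0^\infty(u_0-u_+)\,dx$ converge. Then
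\[
\lim_{t\to\infty}X(t)=X_\infty:=\frac1{v_+-v_-}\int_0^\infty(v_+-v_0)\,dx ,
\]
and therefore $\|(v,u)(t)-(\tv,\tu)(\cdot-\sigma t-X_\infty)\|_{H^1(I_t)}\to0$.
\end{theorem}

\begin{remark}
Theorem \ref{thm1} removes four hypotheses from \cite[Theorems 1.1 and 1.2]{HKKL}: weakness of the shock, smallness of the perturbation, a large initial distance to the boundary, and subsonicity. It also strengthens uniform convergence to convergence in $H^1$. Theorem \ref{thm2} gives convergence to a fixed translate, as in \cite{MM99,HMS03}, and applies in particular to every perturbation in $L^1\cap H^1$. We do not address the limit of $X$ for sonic or supersonic inflow.
\end{remark}

\subsection{Main ideas for the proof}
Contraction with a weight of prescribed shape can fail for strong shocks \cite{BC}. We therefore compare the solution with a deformable monotone pressure $y(t,x)$. The relative entropy of the effective velocity $h=u-v_x/v$ is weighted by $1/y$, and a logarithmic penalty is put on the slope of $y$. This functional and the completion of squares behind it are the constant-viscosity counterparts of those of Mei--Yuan \cite{MY}, who minimize over $y$. Here each level of $y$ is instead transported by an explicit velocity, which we can keep above a positive constant. Thus the comparison wave leaves the boundary whatever the solution does.

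The main obstacle is that the entropy of $h$ enters through an inflow boundary at a rate proportional to $u_x(t,\sigma_-t)^2$, which the entropy dissipation does not control. We use the entropy of $u$ near the boundary and that of $h$ near the shock, and interpolate over a zone of length $L_0+b_0t$. The initial value of the functional is then $O(L_0)$, while the total interpolation error is only $O(\sqrt{L_0})$. Taking $L_0$ large closes the estimate with no smallness assumption. Pointwise bounds on $v$ then follow by the classical arguments of Kanel' \cite{K68}, Kazhikhov--Shelukhin \cite{KS} and Jiang \cite{J99}.

Theorem \ref{thm2} rests on an approximate maximum principle for the characteristic components of the anti-derivatives. Waves behind the shock are reflected by the boundary with coefficient $1$, and by the shock with a coefficient of modulus $(\lambda_--\sigma)/(\lambda_-+\sigma)<1$.

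Three devices in Sections \ref{sec6} and \ref{sec7} have whole-line precedents in other forms. These are observability combined with a weight for incoming waves \cite{WY}, truncated entropies \cite{MY,WY}, and the cancellation of cross-diffusion in the anti-derivatives \cite{WY}. We prove the versions we need.

\subsection{Organization of the paper}
Section \ref{sec2} collects elementary facts. Section \ref{sec3} constructs $y$ and the shift, and reduces Theorem \ref{thm1} to three propositions. They are proved in Sections \ref{sec4}, \ref{sec5} and \ref{sec6}, for both boundary conditions at once. Section \ref{sec7} proves Theorem \ref{thm2}.

\section{Preliminaries}\label{sec2}
Unless indicated otherwise, spatial integrals and norms are over $I_t$, $\|\cdot\|$ is the $L^2$ norm, and $p=p(v)$. A subscript $b$ denotes the value at $x=\sigma_-t$. Positive constants $c,C$ may depend on $\gamma$, the end states and the initial data, but not on time. We set $\alpha=1-1/\gamma\in(0,1)$.

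\subsection{Estimates on the relative quantities}
Let $Q(v)=v^{1-\gamma}/(\gamma-1)$, and write $F(v|w)=F(v)-F(w)-F'(w)(v-w)$ for a function $F$. The next lemma follows from the strict convexity of $Q$ and its behavior at $0$ and $\infty$.

\begin{lemma}\label{lemQ}
Let $v>0$ and $w,w'\in[v_-,v_+]$. Then $Q(v|w)\asymp(v-w)^2$ if $\frac12<p(v)/p(w)<2$, and $Q(v|w)\asymp v+v^{1-\gamma}$ otherwise. Consequently
\[
\ln^2(v/w)\le CQ(v|w),\qquad Q(v|w')\le C\big(Q(v|w)+|w-w'|^2\big).
\]
\end{lemma}

\subsection{Viscous shock wave}
For $y\in[p_+,p_-]$ define
\[
\hv=y^{-1/\gamma},\qquad \hh=u_++\frac{y-p_+}\sigma,\qquad m=-\frac{d\hv}{dy},\qquad n=\sigma(v_+-\hv)-\frac{y-p_+}{\sigma}.
\]
Then $(\hv,\hh)=(v_\pm,u_\pm)$ at $y=p_\pm$, and $n'=\sigma m-1/\sigma$. The function $n$ is strictly concave, has simple zeros at $p_\pm$, and is positive between them. The integrated profile equations are
\begin{equation}\label{prof}
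\tu=u_++\sigma(v_+-\tv),\qquad \tv'=\tv\,n(p(\tv)).
\end{equation}
Hence $\tv'>0$, the profile tends exponentially to its limits, and each of its derivatives is $O(\tv')$.

\subsection{Effective velocity}
Put $s=v_x/v$, $g=u_x/v$ and $h=u-s$. Then
\begin{equation}\label{heq}
h_t=-p_x=\gamma ps,\qquad u_t=g_x+\gamma ps,\qquad(\ln v)_t=g .
\end{equation}
In the inflow problem, the particle $x<0$ enters at time $t_x=x/\sigma_-$ with $v=v_-$. Differentiating $\ln v=\ln v_-+\int_{t_x}^tg\,d\tau$ in $x$ gives the trace
\begin{equation}\label{trace}
s_b=-g_b/\sigma_- .
\end{equation}
For $x\ge0$ we put $t_x=0$.

\section{A priori estimates and proof of the main theorem}\label{sec3}

\subsection{Local existence of solutions}
We use the following standard result; see \cite[Section 3.1]{HKKL}.

\begin{proposition}\label{local}
For data as in Theorem \ref{thm1}, each of the two problems has a unique strong solution on some interval $[0,T_0]$. The time $T_0>0$ depends only on bounds for $\|(v_0-v_+,u_0-u_+)\|_{H^1}$ and $\|1/v_0\|_\infty$.
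\end{proposition}

Let $[0,T_*)$ be the maximal interval of existence.

\subsection{Construction of the comparison pressure and the shift}
For $p>0$ and $y\in[p_+,p_-]$ let
\[
b(p,y)=\sigma\frac py+\frac{\kappa_0}{y}\Big(1-\frac py\Big)_+^2,\qquad\kappa_0=\frac{\sigma\alpha p_+}8 .
\]
Then
\[
b\ge b_0:=\min\Big\{\frac\sigma2,\frac{\kappa_0}{4p_-}\Big\},\qquad b_y\le-\frac p{y^2}\Big(\sigma-\frac{2\kappa_0}y\Big)<0,
\]
and $b,b_p,b_y$ are uniformly Lipschitz in $p$.

Since $p$ need not be Lipschitz in $x$, we replace it by its average $q(t,x)$ over $[x,x+r(t)]$. The function $q$ is positive, and $q,q_x$ are continuous. As $p-p_+\in C([0,T_*);H^1(\R_+))$, we can choose a continuous $r(t)>0$ so small that
\begin{equation}\label{q}
(1+\|p_x\|)\,\|q-p\|_{H^1(\R_+)}\le c_0e^{-t}.
\end{equation}
The small constant $c_0$ is fixed in Lemma \ref{lemE}.

Fix a smooth $\bar y$ with $\bar y=p_-$ on $(-\infty,0]$, $\bar y'<0$ on $(0,1)$ and $\bar y=p_+$ on $[1,\infty)$. For a parameter $L_0\ge1$, let $y$ solve
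\begin{equation}\label{yeq}
y_t+By_x=0,\qquad B=b(q,y)+\frac{e^{-t}}y,\qquad y(0,x)=\bar y(x-L_0).
\end{equation}
We solve \eqref{yeq} by characteristics. Since $B$ decreases in $y$ and $\bar y'\le0$, the derivative of a characteristic with respect to its starting point solves a linear equation with a nonnegative source, so it stays positive. Extending $y$ by $p_-$ to the left, we obtain a $C^1$ solution for $t<T_*$. It is nonincreasing in $x$, it equals $p_+$ for large $x$, and
\[
y=p_-\quad\text{for }x\le L(t):=L_0+b_0t .
\]
Let $Z(t)\ge L(t)$ be the characteristic on which $y=p(\tv(0))$. We define
\[
X(t)=Z(t)-\sigma t .
\]

\subsection{A priori estimates}
We evaluate $\hv,\hh,m,n$ at $y(t,x)$ and put
\[
N=-y_x\ge0,\qquad \hs=\frac{\hv_x}{\hv}=\frac N{\gamma y},\qquad R=\frac py,\qquad K=1+\frac{\sigma(h-\hh)}y .
\]
Note that
\begin{equation}\label{Rx}
R_x=\gamma R(\hs-s).
\end{equation}
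Fix an integer $j\ge16/\alpha$ and let $\theta=2/j$. Define $\chi(t,x)=1-(1-(x/L)^3)^j$ for $0\le x\le L=L(t)$, with $\chi=0$ for $x\le0$ and $\chi=1$ for $x\ge L$. Then
\begin{equation}\label{chi}
\chi_t\le0\le\chi_x,\qquad \chi_t^2+\chi_x^2\le CL^{-2}\chi(1-\chi)^{2-\theta},\qquad|\chi_{tx}|\le CL^{-2}(1-\chi)^{1/2}.
\end{equation}
We use the nonnegative densities
\[
e_h=\frac{\frac12(h-\hh)^2+Q(v|\hv)}y,\qquad e_u=\frac{\frac12(u-\hh)^2+Q(v|\hv)}y,\qquad\Pi=\hs\ln\frac{\hs}n-\hs+n ,
\]
with $\Pi=0$ where $y=p_\pm$. The functional and its dissipation are
\[
\cE=\int\Big(\chi e_h+(1-\chi)e_u+\frac\Pi\sigma\Big)dx,\qquad
\cD=\int\Big((1-\chi)\frac{u_x^2}v+\chi\frac{R_x^2}R+N\Theta(R)\Big)dx,
\]
where
\[
\Theta(R)=\frac{R^{1+\alpha}-(1+\alpha)R+\alpha}\alpha\ge\frac12(1-R)_+^2 .
\]
Since $\ln n$ is integrable over $(p_+,p_-)$, we have $\cE(0)\le CL_0$ with $C$ independent of $L_0$.

\begin{proposition}\label{P1}
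If $L_0$ is large enough, then $\sup_{t<T_*}\cE(t)+\int_0^{T_*}\cD\,dt<\infty$.
\end{proposition}

\begin{proposition}\label{P2}
For such $L_0$ and all $t<T_*$,
\[
C^{-1}\le v\le C,\qquad |\dot X(t)|+\|W(t)\|_{H^1}+\int_t^{\min\{t+1,T_*\}}\|g\|_{H^1}^2\,d\tau\le C .
\]
\end{proposition}

\begin{proposition}\label{P3}
If moreover $T_*=\infty$, then \eqref{main1} holds.
\end{proposition}

\subsection{Proof of Theorem \ref{thm1}}
Propositions \ref{local} and \ref{P2} give $T_*=\infty$ and the bounds on $v$. Proposition \ref{P3} gives \eqref{main1}. Finally, $\dot X\in L^2(0,\infty)$ implies $X(t)=o(\sqrt t)$. \qed

\section{Relative entropy estimates}\label{sec4}
This section proves Proposition \ref{P1}. Its constants are independent of $L_0$. We write $\omega=u-u_-$.

\subsection{The weighted relative entropy}
We have $h-\hh=y(K-1)/\sigma$ and $Q(v)/y^2=mR^\alpha/\alpha$. Differentiating at fixed $(v,h)$ gives
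\[
\pa_ye_h=\frac{1-K^2}{2\sigma^2}-m\frac{R^\alpha-1}\alpha .
\]
By \eqref{heq}, $\pa_te_h=-(K-1)p_x/\sigma-(R-1)u_x+y_t\pa_ye_h$. Inserting $p=yR$ and $u-\hh=y(K-1)/\sigma+s$, we get
\[
\pa_te_h+\pa_x\big[(R-1)(u-\hh)\big]=\frac{N(RK-1)}\sigma+R_xs+y_t\pa_ye_h .
\]
In the region $x<L$, where $y=p_-$ and $\hh=u_-$, we also have
\[
\pa_te_u+\pa_x\Big[(R-1)\omega-\frac{\omega g}{p_-}\Big]=-\frac{u_x^2}{p_-v}.
\]
Multiply these identities by $\chi$ and $1-\chi$, and integrate. There is no boundary contribution, because $\chi$, $\omega$ and $\sigma_-e_u$ vanish at $x=\sigma_-t$. Thus
\begin{equation}\label{id}
\frac d{dt}\int\big(\chi e_h+(1-\chi)e_u\big)dx=\int\Big(\frac{N(RK-1)}\sigma+\chi R_xs+y_t\pa_ye_h-\frac{(1-\chi)u_x^2}{p_-v}\Big)dx+\frac{\cI}{p_-},
\end{equation}
where
\[
\cI=\int\Big(\chi_x\omega g+\chi_t\Big(\frac{s^2}2-\omega s\Big)\Big)dx .
\]
The derivation of \eqref{id} did not use \eqref{yeq}, and $\cI$ does not involve $y$.

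\begin{lemma}\label{lemE}
If $c_0$ in \eqref{q} is small enough, then $\cE'+c\cD\le Ce^{-t}+\cI/p_-$.
\end{lemma}

\begin{proof}
The flow of $B$ transports $y$ and the measure $\hs\,dx$. Hence $\int\hs\,dx$ and $\int\hs\ln n\,dx$ are constant, and
\[
\frac d{dt}\int\Pi\,dx=\int(BNn'-B_x\hs)\,dx ,
\]
where $B_x$ is the total derivative. Together with \eqref{id} and $y_t=BN$, this gives
\begin{equation}\label{id2}
\cE'+\int\frac{(1-\chi)u_x^2}{p_-v}dx-\frac\cI{p_-}=\int N\Big(\frac{RK-1}\sigma+B\Gamma\Big)dx+\int\Big(\chi R_xs-\frac{B_x\hs}\sigma\Big)dx ,
\end{equation}
with
\[
\Gamma:=\pa_ye_h+\frac{n'}\sigma=-\frac{K^2+1}{2\sigma^2}+m\frac{1+\alpha-R^\alpha}\alpha\le\frac{2m}\alpha .
\]
Split $B=\sigma R+B_1+B_2$, where
\[
B_1=\frac{\kappa_0}y(1-R)_+^2,\qquad B_2=b(q,y)-b(p,y)+\frac{e^{-t}}y .
\]

\noindent$\bullet$ (The part $\sigma R$): We have the algebraic identity
\[
\frac{RK-1}\sigma+\sigma R\Gamma=n'-\frac{R(K-1)^2}{2\sigma}-\sigma m\Theta(R).
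\]
Moreover $\int Nn'\,dx=n(p_-)-n(p_+)=0$. Since $\chi=1$ on the support of $\hs$, \eqref{Rx} gives $\chi R_xs-R_x\hs=-\chi R_x^2/(\gamma R)$. With $\sigma R$ in place of $B$, the right-hand side of \eqref{id2} is therefore at most
\begin{equation}\label{good}
-\int\Big(\sigma mN\Theta(R)+\frac{\chi R_x^2}{\gamma R}\Big)dx .
\end{equation}

\noindent$\bullet$ (The part $B_1$): The choice of $\kappa_0$ gives $B_1\Gamma\le\sigma m\Theta/2$. Since $(1/y)_x=\gamma\hs/y$,
\[
-\frac{B_{1x}\hs}\sigma=\frac{\kappa_0}{\sigma y}\Big(2(1-R)_+\hs R_x-\gamma(1-R)_+^2\hs^2\Big)\le\frac{\kappa_0\chi R_x^2}{\sigma\gamma y}\mathbf 1_{\{R<1\}}\le\frac{\chi R_x^2}{8\gamma R}.
\]
These terms use at most half of \eqref{good}.

\noindent$\bullet$ (The part $B_2$): For small $c_0$, \eqref{q} gives $0\le B_2\le Ce^{-t}$, so $\int NB_2\Gamma\,dx\le Ce^{-t}$. It also gives
\begin{align*}
-B_{2x}\hs&\le C\hs\big(|q_x-p_x|+|q-p||p_x|\big)+\big(C|q-p|-\gamma e^{-t}/y\big)\hs^2\\
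&\le Ce^{t}\big(|q_x-p_x|+|q-p||p_x|\big)^2 .
\end{align*}
The integral of the last expression over $\R_+$ is at most $Ce^{-t}$.
\end{proof}

\subsection{Rough bounds}
For $a>0$, let $(\bar v_a,\bar u_a)$ be $(\hv,\hh)$ evaluated at $\bar y_a=\bar y(\cdot-a)$. Put
\[
F(t,a)=\int\Big(\frac{(u-\bar u_a)^2}2+Q(v|\bar v_a)\Big)dx .
\]

\begin{lemma}\label{rough}
Suppose that $M\ge1$ and
\begin{equation}\label{boot}
\sup_{[0,T]}\cE+\int_0^T\cD\,dt\le M .
\end{equation}
Then the following hold on $[0,T]$, with constants independent of $M$.
\begin{enumerate}
\item $\chi R\le C(1+M\cD)$. If $R\le\frac14$ at a point where $\chi\ge\frac12$, then $M\cD\ge c$.
\item If $t_0\le t$ and $a\ge L(t)$, then
\[
F(t,a)+\int_{t_0}^t\!\int\frac{u_x^2}v\,dx\,d\tau\le C\big(F(t_0,a)+M^2+(t-t_0)^2\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemma \ref{lemQ}, the set where $R\notin(\frac12,2)$ has measure at most $CM$. If $R(x)>2$, integrate $(\sqrt R)_x$ from $x$ to the first point on its right where $R=2$. Since $\chi$ is nondecreasing, we get $\chi(x)(\sqrt{R(x)}-\sqrt2)^2\le CM\cD$. The same argument with the level $\frac12$ gives the second assertion.

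(2) The equations and the boundary conditions give
\[
\pa_tF+\int\frac{u_x^2}vdx=\int\Big(\bar u_a'\frac{u_x}v-\bar u_a'(p-\bar y_a)-\bar y_a'(u-\bar u_a)\Big)dx .
\]
The integrand on the right is supported in $[a,a+1]$, where $\chi=1$ up to time $t$. By (1) and $1/v\le1+p$, the right-hand side is at most $\frac12\int u_x^2/v\,dx+C(1+M\cD+\sqrt F)$. Integrating in time and using \eqref{boot} proves (2).
\end{proof}

\subsection{Estimate on the interpolation zone}

\begin{lemma}\label{lemI}
Assume \eqref{boot} with $M=AL_0$, $A\ge1$. For every $\kappa>0$,
\[
\cI\le\kappa\cD+C_{A,\kappa}\Big(ML^{3\theta-2}+\big(M^{2-\alpha}L^{2\theta-2}\big)^{1/\alpha}\Big)\qquad\text{on }[0,T].
\]
\end{lemma}

\begin{proof}
In this proof constants may depend on $A$ and $\kappa$. Note that $M+t\le CL$. Lemma \ref{rough}(2) with $t_0=0$ and $a=L(t)$ gives $F(t,L)\le CL^2$. Since $s=(u-\hh)-(h-\hh)$, it follows that for each fixed $C_1$,
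\begin{equation}\label{poly}
\int_0^{C_1L}(\omega^2+\chi s^2)\,dx\le CL^2 .
\end{equation}
If $0<x<L$ and $R(x)<\frac12$, let $x'>x$ be the first point where $R=\frac12$. By Lemma \ref{lemQ}, $\int_x^{x'}(1+v)\le CM$. Integrating $(\sqrt v)_x=\sqrt v\,s/2$ over $(x,x')$ and using \eqref{poly}, we obtain
\begin{equation}\label{kanel}
\chi v\le CL^3\qquad\text{on }(0,L).
\end{equation}

\noindent$\bullet$ (The term with $\chi_x$): By \eqref{chi} and Young's inequality,
\[
\int\chi_x\omega g\,dx\le\frac\kappa3\cD+\frac C{L^2}\Big(\sup\frac\chi v\Big)\int_0^L(1-\chi)^{1-\theta}\omega^2dx .
\]
Lemma \ref{rough}(1) gives $\chi/v\le(\chi p)^{1/\gamma}\le C(1+M\cD)^{1-\alpha}$. By H\"older's inequality, \eqref{boot} and \eqref{poly}, the last integral is at most $CM^{1-\theta}L^{2\theta}$. Young's inequality with exponents $1/(1-\alpha)$ and $1/\alpha$ then yields
\[
\int\chi_x\omega g\,dx\le\frac{2\kappa}3\cD+CML^{2\theta-2}+C\big(M^{2-\alpha}L^{2\theta-2}\big)^{1/\alpha}.
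\]

\noindent$\bullet$ (The terms with $\chi_t$): We discard $\chi_ts^2/2\le0$ and integrate by parts:
\begin{align*}
-\int\chi_t\omega s\,dx&=\int(\chi_{tx}\omega+\chi_tu_x)\ln\frac v{v_-}\,dx\\
&\le\frac\kappa3\cD+\frac C{L^2}\int_0^L\Big((1-\chi)\omega^2+(1+\chi v)\ln^2\frac v{v_-}\Big)dx .
\end{align*}
By Lemma \ref{lemQ}, $(1+\chi v)\ln^2(v/v_-)\le C(1+(\chi v)^\theta)Q(v|v_-)$. In view of \eqref{kanel}, the last term is at most $CML^{3\theta-2}$.
\end{proof}

\subsection{Proof of Proposition \ref{P1}}
Assume \eqref{boot} with $M=AL_0$. Since $\theta\le\alpha/8$,
\[
\int_0^\infty\Big(ML^{3\theta-2}+\big(M^{2-\alpha}L^{2\theta-2}\big)^{1/\alpha}\Big)dt\le C_A\big(L_0^{3\theta}+L_0^{2\theta/\alpha}\big)\le C_A\sqrt{L_0}.
\]
Lemmas \ref{lemE} and \ref{lemI}, with $\kappa$ small, now give
\[
\sup_{[0,T]}\cE+\int_0^T\cD\,dt\le C_0L_0+C_A\sqrt{L_0}.
\]
Here $C_0\ge1$ is independent of $A$ and $L_0$, and $\cE(0)\le C_0L_0$. Choose $A=3C_0$, and then $L_0$ so large that the right-hand side is at most $2C_0L_0$. By continuity, \eqref{boot} holds for every $T<T_*$. \qed

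\section{Uniform $H^1$ estimates}\label{sec5}
We prove Proposition \ref{P2}. From now on $L_0$ is fixed, and constants may depend on it. In particular, Lemma \ref{lemI} gives $\cI\le C(1+\cD)$.

We have $\Pi\ge n/2-\hs\ln2$ and $\int\hs\,dx=\ln(v_+/v_-)$, so $\int n\,dx\le C$. As the zeros of $n$ are simple,
\begin{equation}\label{width}
\int N|x-Z|\,dx=\int_{x<Z}(p_--y)\,dx+\int_{x>Z}(y-p_+)\,dx\le C .
\end{equation}

\subsection{The mechanical energy}
Call a time \emph{good} if $R>\frac14$ wherever $\chi\ge\frac12$. By Lemma \ref{rough}(1), the other times form a set of finite measure. Fix $\tau_0$ exceeding this measure by one. We claim that
\begin{equation}\label{Fbd}
F(t,a(t))\le C,\qquad a(t):=Z\big((t-\tau_0)_+\big)+b_0\tau_0 .
\end{equation}
Note that $a(t)\ge L(t)$. For $t\le\tau_0$ the claim follows from Lemma \ref{rough}(2) with $t_0=0$.

Fix $t>\tau_0$ and $a=a(t)$. On $[t-\tau_0,t]$, let $\bar E$ be $\int(\chi e_h+(1-\chi)e_u)\,dx$ computed with the stationary function $\bar y_a$ in place of $y$. By \eqref{width} and Lemma \ref{lemQ}, $\bar E(t-\tau_0)\le C$. Apply \eqref{id} to $\bar y_a$. We have $R_xs\le\gamma R(\hs^2-s^2)/2$ by \eqref{Rx}, and $p\le C(1+\cD)$ on $[a,a+1]$. Therefore
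\[
\bar E'+c\int\chi ps^2dx\le C(1+\cD)\big(1+\sqrt{\bar E}\big).
\]
It follows that $\bar E\le C$ and $\iint\chi ps^2\le C$ on this time interval. The interval thus contains a good time $t_0$ at which $\int\chi ps^2dx\le C$. At that time,
\[
F(t_0,a)\le C\bar E(t_0)+\int_{\{\chi\ge1/2\}}s^2dx\le C .
\]
Lemma \ref{rough}(2) now gives \eqref{Fbd}.

\subsection{Pointwise bounds on $v$}
Fix a particle $x$. For $t\ge t_x$ the interval $[x,x+1]$ lies in $\overline{I_t}$, and \eqref{Fbd} gives
\begin{equation}\label{loc}
\int_x^{x+1}\big(|u|+v+v^{1-\gamma}+|\ln v|\big)\,dx'\le C .
\end{equation}
By Jensen's inequality, $\pi(t):=\int_x^{x+1}p\,dx'\ge c$. The stress $S=p-g=p-(\ln v)_t$ satisfies $S_x=-u_t$. Hence \eqref{loc} implies that, for $x'\in[x,x+1]$ and $t_x\le\tau\le t$,
\[
\int_\tau^tS(\cdot,x')=\int_\tau^t\!\int_x^{x+1}S+O(1)=\int_\tau^t\pi+O(1).
\]
Solving $(v^\gamma)_t=\gamma-\gamma Sv^\gamma$, we find
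\begin{equation}\label{rep}
v^\gamma(t,x')\asymp v^\gamma(t_x,x')\,e^{-\gamma\int_{t_x}^t\pi}+\int_{t_x}^te^{-\gamma\int_\tau^t\pi}\,d\tau .
\end{equation}
Take $x'=x$. Since $v(t_x,x)$ is $v_0(x)$ or $v_-$, we get $v\le C$ everywhere. In particular $v(t_x,x')\le Cv(t_x,x)$, and then \eqref{rep} gives $v(t,x')\le Cv(t,x)$. The bound on $v^{1-\gamma}$ in \eqref{loc} forces $v(t,x)\ge c$.

Consequently $B$ and $\dot Z$ are bounded, so $|a(t)-Z(t)|\le C$. With $\bar u=\bar u_{Z(t)}$, \eqref{Fbd} and Lemma \ref{rough}(2) yield
\begin{equation}\label{L2}
\|W\|+\|u-\bar u\|+\int_t^{\min\{t+1,T_*\}}\|g\|^2d\tau\le C .
\end{equation}

\subsection{The derivatives}
By \eqref{heq}, \eqref{trace} and \eqref{L2},
\[
\frac d{dt}\|h-\bar u\|^2=2\int(u-\bar u-s)(\gamma ps-\bar u_t)\,dx+|\sigma_-|s_b^2\le-c\|s\|^2+C+Cg_b^2 ,
\]
where the boundary term is absent for the wall. Since $u_t=-\sigma_-vg$ at the boundary,
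\[
\frac d{dt}\int vg^2dx=-2\int g_xu_t\,dx-\int vg^3dx+\sigma_-(vg^2)_b\le-\|g_x\|^2+C\|s\|^2+C\|g\|^{10/3}.
\]
Here we used $\|g\|_\infty^2\le2\|g\|\|g_x\|$, which also controls $g_b^2$. For small $\kappa>0$, the quantity $H=1+\|h-\bar u\|^2+\kappa\int vg^2dx$ therefore satisfies
\[
H'+cH+c\|g_x\|^2\le C(1+\|g\|^2)H^{2/3}.
\]
Thus $(H^{1/3})'+cH^{1/3}\le C(1+\|g\|^2)$, and $H$ is bounded by \eqref{L2}. Integrating the last display over unit time intervals gives the bound on $g_x$. This proves Proposition \ref{P2}. \qed

\section{Long-time behavior}\label{sec6}
We prove Proposition \ref{P3}. Put $z=x-Z(t)$. Profiles are evaluated at $z$, and $\tp=p(\tv)$.

Now that $R$ is bounded above and below, $\Theta(R)\asymp(R-1)^2$ and $|B-\sigma|\le C(|R-1|+e^{-t})$. For $x$ in the support of $N$, we have $|R(Z)-1|^2\le2|R(x)-1|^2+C|z|\cD$. Averaging against $N\,dx$ and using \eqref{width} gives $|R(Z)-1|^2\le C\cD$. Therefore
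\begin{equation}\label{small}
|\dot X|^2+\|y_t+\sigma y_x\|_{L^1}^2\le C(\cD+e^{-t}),\qquad|R-1|^2\le C(1+|z|)\cD\quad\text{where }\chi\ge\tfrac12 .
\end{equation}

\subsection{Uniform convergence}

\begin{lemma}\label{unif}
$\|W(t)\|_\infty+|\dot X(t)|\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
By Proposition \ref{P2} and the equations, $(v,u)$ is uniformly continuous in $(t,x)$. So is $y$, because the bound on $\int\Pi\,dx$ makes $\hs$ uniformly integrable and $B$ is bounded. The function $w=u+\sigma v-u_+-\sigma v_+$ is bounded in $L^2(I_t)$.

Let $t_k\to\infty$ and $x_k\in\overline{I_{t_k}}$. Along a subsequence, $(v,u,y)(t_k+\cdot,x_k+\cdot)$ converges locally uniformly on $[0,\infty)^2$, and the limit solves \eqref{NS} weakly. The translates of $\chi$ converge to a constant. We use $\cD\in L^1$ in two cases.

If this constant is less than $1$, the limit has $y=p_-$ and $u_x=0$. The bound on $\cE$ forces $u=u_-$. Then $p_x=0$, and the same bound forces $v=v_-$.

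If the constant is $1$, the limit has $R_x=0$, hence $R=1$. By \eqref{small}, it satisfies $w_x=v_t+\sigma v_x=0$, hence $w=0$.

In both cases $R=1$ and $w=0$ in the limit. Thus $\|R-1\|_\infty+\|w\|_\infty\to0$, and $\dot X\to0$.

Now take $x_k=Z(t_k)$. The limit is defined for all $x\in\R$ and is a traveling wave of speed $\sigma$. Its end states are $(v_\pm,u_\pm)$ by \eqref{width}, and $v=\tv(0)$ at the origin. By \eqref{prof} it is $(\tv,\tu)$. Hence $y(t,Z(t)+\cdot)\to p(\tv)$ locally uniformly, and uniformly by monotonicity. This proves the lemma.
\end{proof}

\subsection{Integrability of the dissipation}
Since $Z\ge b_0t$, the values of $\tv'$ and $\psi$ at the boundary are $O(e^{-ct})$. In the inflow case so is $\phi_b$. Fix such a $c\le1$ and put
\[
d=\cD+e^{-ct}(1+g_b^2),\qquad\cN=\int\tv'|W|^2dx,\qquad\cD_1=\|W_x\|^2+\|\psi_{xx}\|^2 .
\]
Then $d\in L^1(0,\infty)$ by Propositions \ref{P1} and \ref{P2}, and
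\begin{equation}\label{ptw}
|W(t,x)|^2\le C\cN+C(1+|z|)\cD_1 .
\end{equation}
Let
\[
s_1=s-\frac{\tv'}{\tv}=\frac{\phi_x}v+O(\tv'\phi),\qquad g_1=g-\frac{\tu'}{\tv}=\frac{\psi_x}v+O(\tv'\phi).
\]
The perturbation satisfies
\begin{equation}\label{pert}
\begin{gathered}
\phi_t-\psi_x=\dot X\tv',\qquad\psi_t+(p-\tp)_x=g_{1x}+\dot X\tu',\\
(\psi-s_1)_t+(p-\tp)_x=O(\dot X\tv').
\end{gathered}
\end{equation}
For $\eta=\psi^2/2+Q(v|\tv)$ and $\eta_1=(\psi-s_1)^2/2+Q(v|\tv)$, this gives
\begin{align}
\eta_t+\big((p-\tp-g_1)\psi\big)_x+\psi_x^2/v&=O\big(\tv'|W|(|W|+|\dot X|+|\psi_x|)\big),\label{eta}\\
\eta_{1t}+\big((p-\tp)\psi\big)_x+\gamma ps_1^2&=O\big(\tv'(|W|+|s_1|)(|W|+|\dot X|)\big).\notag
\end{align}
From $vg_1=\psi_x-\phi\tu'/\tv$ we also get
\[
(vg_1^2)_t=2g_1\psi_{xt}-u_xg_1^2+O\big(\tv'|g_1|(|W|+|\dot X|+|\psi_x|)\big).
\]
We integrate these three identities. At the boundary we use \eqref{trace} and $(\psi_t+\sigma_-\psi_x)_b=O(e^{-ct})$. With \eqref{small}, $\|u_x\|\le C$ and $\|g_1\|_\infty^2\le2\|g_1\|\|g_{1x}\|$, we obtain
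\begin{align*}
\frac d{dt}\int\eta\,dx+c\|\psi_x\|^2&\le C(\cN+d),\\
\frac d{dt}\int\eta_1\,dx+c\|s_1\|^2&\le C(\cN+d+\|g_1\|\|g_{1x}\|),\\
\frac d{dt}\int vg_1^2\,dx+\|g_{1x}\|^2&\le C(\cN+d+\|s_1\|^2+\|\psi_x\|^2).
\end{align*}
Let $\cH=\int(A\eta+\eta_1+\kappa vg_1^2)\,dx$, with $\kappa$ small and then $A$ large. Then
\begin{equation}\label{Hineq}
\cH\asymp\|W\|_{H^1}^2,\qquad\cH'+c\cD_1\le C(\cN+d).
\end{equation}

\begin{lemma}\label{integ}
The function $d_1:=d+\cN+\cD_1$ belongs to $L^1(0,\infty)$.
\end{lemma}

\begin{proof}
For $\ell\ge1$ put $\cR=\ell^{-1}\int_{\ell<z<2\ell}|W|^2dx$.

\emph{Step 1: waves ahead of the shock.} Let $a_0$ be smooth and nondecreasing, zero on $(-\infty,\frac12]$ and constant on $[3,\infty)$, with $a_0'\ge1$ on $[1,2]$. Since $\sigma>\lambda_+$, Lemma \ref{unif} shows that $\dot Z\eta-(p-\tp)\psi\ge c|W|^2$ on $z\ge\ell/2$ when $\ell$ and $t$ are large. Multiply \eqref{eta} by $a_0(z/\ell)$ and integrate. We treat the flux $g_1\psi$ by Young's inequality, and the terms containing $\tv'$ by \eqref{ptw} and the exponential decay of $\tv'$. The result is
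\begin{equation}\label{ahead}
\frac d{dt}\int a_0(z/\ell)\eta\,dx+c\cR\le\frac C\ell(\cN+\cD_1)+Cd ,
\end{equation}
with $c,C$ independent of $\ell$.

\emph{Step 2: observability.} We claim that there is $C_*$ such that, for each large $\ell$, there are $C_\ell,T_\ell$ with
\begin{equation}\label{obs}
\int_t^{t+1}\cN\le\int_t^{t+1}\big(C_*\cR+\ell^{-1}\cD_1+C_\ell d\big)\qquad\text{for }t\ge T_\ell .
\end{equation}
Suppose this fails for given $C_*$ and $\ell$. Then there are $t_k\to\infty$ with
\[
m_k^2:=\int_{t_k}^{t_k+1}\cN>\int_{t_k}^{t_k+1}\big(C_*\cR+\ell^{-1}\cD_1+kd\big).
\]
Regard $W(t_k+\cdot)/m_k$ as a function of $(t,z)$, for $0<t<1$. By \eqref{ptw} it is bounded in $L^2_tH^1_{\rm loc}$. By \eqref{pert} and \eqref{small}, its time derivative is bounded in $L^2_tH^{-1}_{\rm loc}$. A subsequence therefore converges in $L^2_tL^2_{\rm loc}$. In this step we denote the limit again by $W=(\phi,\psi)$. Since \eqref{ptw} controls the tails,
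\begin{equation}\label{lim}
\int_0^1\cN\,dt=1,\qquad\int_0^1\cR\,dt\le\frac1{C_*},\qquad W_z\in L^2((0,1)\times\R).
\end{equation}
By Lemma \ref{unif} and \eqref{small}, the limit solves
\[
\phi_t=(\psi+\sigma\phi)_z,\qquad\psi_t=\Big(\sigma\psi-p'(\tv)\phi+\frac{\psi_z}{\tv}-\frac{\tu'\phi}{\tv^2}\Big)_z .
\]
Again by \eqref{small}, $v-\hv=O(\sqrt d)$ for bounded $z$ and large times, and $\|\hv_t+\dot Z\hv_x\|_{L^1}=O(\sqrt d)$. Also $\hv=\tv$ at $z=0$. Hence the limit satisfies $\phi_t=0$ and $\phi|_{z=0}=0$.

It follows that $\psi+\sigma\phi=a_1(t)$ and
\[
a_1'(t)=-\pa_z\Big[\sigma(\phi/\tv)_z+(\sigma^2+p'(\tv))\phi\Big].
\]
The bracket is thus affine in $z$. Since $\phi_z\in L^2$ and $\phi=O(\sqrt{|z|})$, it equals a constant $a_2$, and $a_1$ is constant too. Now $\sigma^2+p'(v_+)>0>\sigma^2+p'(v_-)$. Solving the linear equation from $z=0$ gives $\phi=a_2\phi_*$, where $\phi_*$ is a fixed bounded function with $\phi_*(+\infty)=(\sigma^2-\lambda_+^2)^{-1}\ne0$. Hence
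\[
\cN\le C(a_1^2+a_2^2)\le C'\cR
\]
for all large $\ell$, with $C'$ independent of $\ell$ and $C_*$. For $C_*=2C'$ this contradicts \eqref{lim}, which proves \eqref{obs}.

\emph{Step 3.} Sum \eqref{obs} over consecutive unit intervals, and use \eqref{ahead} and \eqref{Hineq}. For a large $T$ and all integers $k\ge1$,
\[
\int_T^{T+k}\cN\le\frac C\ell\int_T^{T+k}\cN+C_\ell' .
\]
Taking $\ell$ large gives $\cN\in L^1$. Then $\cD_1\in L^1$ by \eqref{Hineq}.
\end{proof}

\subsection{Proof of Proposition \ref{P3}}
By \eqref{small} and Lemmas \ref{unif} and \ref{integ}, it remains to prove that $\|W\|_{H^1}\to0$. The functions $r_\pm=\psi\pm\int_{\tv}^v\lambda$ satisfy
\[
(\pa_t\mp\lambda(v)\pa_x)r_\pm=g_{1x}+O\big(\tv'(|W|+|\dot X|)\big).
\]
For $\e>0$, let $f$ be the even function with $f(0)=f'(0)=0$ and $f''=\mathbf 1_{[-\e,\e]}$. Put $\mu=\lambda^{-1/2}$, so that $(\mu\lambda)'=-\mu'\lambda$. Then, uniformly in $\e$,
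\[
\big(\mu(v)f(r_\pm)\big)_t\mp\big((\mu\lambda)(v)f(r_\pm)\big)_x=\mu'(v)f(r_\pm)r_{\pm x}+\mu(v)f'(r_\pm)g_{1x}+O\big(\tv'(|W|^2+|\dot X|^2)\big).
\]
We integrate and add the two identities. In the first term on the right, replacing $\mu'(v)$ by $\mu'(\tv)$ costs $O(d_1)$, because
\[
\int|W|^3|W_x|\,dx\le C\|W\|^2\|W_x\|^2 .
\]
What remains is $\mu'(\tv)\pa_x\int_0^{r_\pm}f$. Integrating this term and the viscous term by parts leaves $O(d_1)$ and boundary terms.

The boundary terms are $O(d)$. In the inflow case this holds because $W_b=O(e^{-ct})$. At the wall, $r_++r_-=O(e^{-ct})$, the function $f$ is even, and $f'$ and $\int_0^rf$ are odd, so the contributions of $r_+$ and $r_-$ cancel up to $O(d)$. Therefore
\[
\frac d{dt}\int\mu(v)\big(f(r_+)+f(r_-)\big)dx\le Cd_1 ,
\]
with $C$ independent of $\e$. By Lemma \ref{unif}, $|r_\pm|\le\e$ for large $t$. So for every $T$,
\[
\limsup_{t\to\infty}\|W(t)\|^2\le C\int\big(f(r_+)+f(r_-)\big)(T,x)\,dx+C\int_T^\infty d_1\,dt .
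\]
Let $\e\to0$, using dominated convergence, and then let $T\to\infty$. This gives $\|W\|\to0$. Since $\cD_1\in L^1$, we have $\liminf\cH=0$. As $\cH'\le Cd_1$, we conclude that $\cH\to0$. \qed

\section{The asymptotic position of the shock}\label{sec7}
We now assume the hypotheses of Theorem \ref{thm2}. In particular, $-\lambda_-<\sigma_-$.

\subsection{Anti-derivatives}
Define
\begin{align*}
\Phi_+&=-\int_x^\infty(v-v_+),&\Phi_-&=\Phi_++\delta(x-\sigma t-X_\infty),\\
\Psi_+&=-\int_x^\infty(u-u_+),&\Psi_-&=\Psi_+-\sigma\delta(x-\sigma t-X_\infty).
\end{align*}
Integrating \eqref{NS} in time shows that these improper integrals converge, locally uniformly in $t$. For $\iota\in\{+,-\}$, \eqref{NS} and \eqref{RH} give
\[
\pa_x\Phi_\iota=v-v_\iota,\qquad\pa_t\Phi_\iota=\pa_x\Psi_\iota=u-u_\iota,\qquad\pa_t\Psi_\iota=g-(p-p_\iota).
\]
Hence $\Phi_-$ is constant along the boundary. By the definition of $X_\infty$,
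\begin{equation}\label{bd}
\Phi_-(t,\sigma_-t)=0 .
\end{equation}
Choose a $C^1$ function $k(t)\to\infty$ with $\dot k\to0$ and $k\|W\|_\infty\to0$. For large $t$, put
\[
Z_\pm=Z\pm k,\qquad\Omega_+(t)=[Z_+,\infty),\qquad\Omega_-(t)=[\sigma_-t,Z_-].
\]
Integrating across $[Z_-,Z_+]$ and using \eqref{norm} and \eqref{prof}, we find
\begin{equation}\label{jump}
(\Phi_-,\Psi_-)(t,Z_-)=(\Phi_+,\Psi_+)(t,Z_+)+\delta(X-X_\infty)(1,-\sigma)+o(1).
\end{equation}
For $\Lambda\in\{\lambda_\iota,-\lambda_\iota\}$, set
\[
G=G_\iota^\Lambda=\Psi_\iota-\Lambda\Phi_\iota,\qquad\nu=\frac1{2v_\iota},\qquad\cL=\pa_t+\Lambda\pa_x-\nu\pa_x^2 .
\]

\begin{lemma}\label{sub}
For each $\iota$, each $\Lambda$ and each sign $\pm$, there is a function $f$, defined for large $t$, such that
\[
\cL f\le C\big(f_x^2+e^{-c|z|}\big)\quad\text{in }\Omega_\iota(t),\qquad\lim_{t\to\infty}\sup_{\Omega_\iota(t)}\big(|f\mp G|+|f_x|\big)=0 .
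\]
It is locally absolutely continuous in $t$, and $f,f_x,f_{xx}$ are continuous.
\end{lemma}

\begin{proof}
We work in $\iota z>0$, where $(v-v_\iota,u-u_\iota)=W+O(e^{-c|z|})$. We have $G_t+\Lambda G_x=g-p(v|v_\iota)$. For $G_0=G-\frac12\ln(v/v_\iota)$ it follows that, in distributions,
\begin{align*}
\cL G_0&=-p(v|v_\iota)+\Big(\frac1{2v}-\nu\Big)(u_x-\Lambda v_x)+\frac\nu2s_x\\
&=\frac\nu2s_{1x}+O\big(|W|^2+|W_x|^2+e^{-c|z|}\big).
\end{align*}
By \eqref{eta}, the function $Y=\int_x^\infty\eta$ satisfies
\[
\cL Y=-\frac\Lambda2(\psi+\Lambda\phi)^2+O\big(|W|^3+|W||W_x|+e^{-c|z|}+d_1\big).
\]
Put $r=\psi-\Lambda\phi$, so that $|W|^2\asymp r^2+(\psi+\Lambda\phi)^2$. For a large constant $A$ and large $t$, the function $f_0=\pm G_0+AY/\Lambda$ therefore satisfies
\begin{equation}\label{f0}
\cL f_0\le\pm\frac\nu2s_{1x}+C\big(r^2+|W_x|^2+e^{-c|z|}+d_1\big).
\end{equation}

Let $J$ be averaging over $(x,x+1)$ against a fixed smooth, nonnegative, compactly supported kernel of mass one. Extend $s_1$ by zero outside $I_t$. Let $\varrho$ solve $\cL\varrho=\pm\frac\nu2(Js_1)_x$ on $\R$ with zero initial value. The energy estimate and the heat kernel give
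\[
\int_0^\infty\|\varrho_x\|_{H^1}^2dt\le C\int_0^\infty\|s_1\|^2dt<\infty,\qquad
\|\varrho(t)\|_{W^{1,\infty}}\le C\int_0^t\frac{\|s_1(\tau)\|}{(1+t-\tau)^{3/4}}\,d\tau .
\]
The last expression is a convolution of two $L^2$ functions, so it tends to zero.

Let $f_1=Jf_0-\varrho$. Then
\[
f_{1x}=\pm J(r-s_1/2)-(A/\Lambda)J\eta-\varrho_x+O(e^{-c|z|}).
\]
Moreover, since $\|W\|_\infty^4\le C\|W_x\|^2$,
\[
J(|W_x|^2)+|Js_1|^2+|J\eta|^2\le Cd_1,\qquad J(r^2)\le(Jr)^2+Cd_1 .
\]
Applying $J$ to \eqref{f0} thus gives
\[
\cL f_1\le C(f_{1x}^2+e^{-c|z|})+d_2(t),\qquad d_2=C\big(d_1+\|\varrho_x\|_{H^1}^2\big)\in L^1 .
\]
Take $f=f_1+\int_t^\infty d_2$. The stated limit follows from $\|W\|_{H^1}\to0$ and $k\to\infty$.
\end{proof}

\subsection{A maximum principle}
Let $x_\Lambda(t)$ be the end of $\Omega_-(t)$ through which the characteristics of speed $\Lambda$ enter. Thus $x_\Lambda=\sigma_-t$ for $\Lambda=\lambda_-$, and $x_\Lambda=Z_-$ for $\Lambda=-\lambda_-$.

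\begin{lemma}\label{max}
Let $\e>0$. For every sufficiently large $T$ there is $C_T$ such that, for $t\ge T$,
\begin{align*}
\sup_{\Omega_+(t)}|G_+^\Lambda|&\le4\e+C_Te^{-ct},\\
\sup_{\Omega_-(t)}|G_-^\Lambda|&\le\sup_{T\le\tau\le t}|G_-^\Lambda(\tau,x_\Lambda(\tau))|+4\e+C_Te^{-ct}.
\end{align*}
\end{lemma}

\begin{proof}
Let $f$ be given by Lemma \ref{sub}, and work on a time interval $[T,t_1]$. For a curve $\xi(t)$, write $E^\pm_\xi=e^{\pm\kappa(x-\xi(t))}$. Then
\[
\cL E^\pm_\xi=\kappa\big(\pm(\Lambda-\dot\xi)-\nu\kappa\big)E^\pm_\xi .
\]
For $\iota=-$, let $m_0=\sup_{T\le\tau\le t_1}|f(\tau,x_\Lambda(\tau))|$. We use the barriers
\[
\bar f=\begin{cases}
\e+\e E^-_{Z_+}+C_TE^-_{\sigma't},&\iota=+,\quad\lambda_+<\sigma'<\sigma,\\[2pt]
m_0+\e E^+_{Z_-}+C_TE^+_{\sigma't},&\iota=-,\ \Lambda=\lambda_-,\quad\sigma<\sigma'<\lambda_-,\\[2pt]
m_0+\e(1-E^+_{Z_-})+\e E^-_{\sigma_-t}+C_TE^-_{\sigma't},&\iota=-,\ \Lambda=-\lambda_-,\quad-\lambda_-<\sigma'<\sigma_- .
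\end{cases}
\]
In each line the $x$-derivatives of the nonconstant terms have the same sign. Since $\dot Z_\pm\to\sigma$, we have $\cL\bar f\ge c_1|\bar f_x|$ for some $c_1>0$, if $\kappa$ is small and $t$ is large.

Let $C$ be the constant of Lemma \ref{sub}. For $T$ large, independently of $C_T$, the following hold in $\Omega_\iota(t)$ for $t\ge T$:
\[
|f\mp G|<\frac\e2,\qquad|f_x|<\kappa\e,\qquad C|f_x|\le\frac{c_1}2,\qquad Ce^{-c|z|}<\frac{c_1}2|\bar f_x| .
\]
The last inequality uses $\kappa\le c$ and $k\to\infty$. Recall also that $G_+^\Lambda\to0$ as $x\to\infty$, locally uniformly in time. We can therefore choose $C_T$ so that $f\le\bar f$ at time $T$. If $f-\bar f$ were positive somewhere, it would attain a positive maximum at a later time.

This maximum cannot lie on $x=x_\Lambda$, where $f\le m_0\le\bar f$. At an end where the characteristics leave, $\bar f$ decreases into the region with slope at least $\kappa\e>|f_x|$, so the maximum cannot lie there either. At an interior maximum, $f_x=\bar f_x$ and $f_{xx}\le\bar f_{xx}$, while
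\[
C(f_x^2+e^{-c|z|})<c_1|\bar f_x|\le\cL\bar f .
\]
By continuity, $(f-\bar f)_t<0$ almost everywhere nearby, which contradicts maximality.

Hence $f\le\bar f$. In each case the last term of $\bar f$ decays exponentially in time, uniformly on $\Omega_\iota(t)$. Using both signs in Lemma \ref{sub} proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
The first estimate of Lemma \ref{max}, for both values of $\Lambda$, gives $(\Phi_+,\Psi_+)(t,Z_+)\to0$. Put $\Delta(t)=\delta|X(t)-X_\infty|$. By \eqref{jump} and \eqref{bd},
\[
|G_-^{\pm\lambda_-}(t,Z_-)|=(\lambda_-\pm\sigma)\Delta(t)+o(1),\qquad G_-^{\lambda_-}(t,\sigma_-t)=G_-^{-\lambda_-}(t,\sigma_-t).
\]
Apply the second estimate with $\e=1$, first for $\Lambda=\lambda_-$ and then for $\Lambda=-\lambda_-$. We obtain
\[
(\lambda_-+\sigma)\sup_{[T,t]}\Delta\le(\lambda_--\sigma)\sup_{[T,t]}\Delta+C ,
\]
so $\Delta$ is bounded. Now let $t\to\infty$, $T\to\infty$ and $\e\to0$ in the same estimate, in that order. This yields
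\[
(\lambda_-+\sigma)\limsup_{t\to\infty}\Delta\le\limsup_{t\to\infty}|G_-^{\lambda_-}(t,\sigma_-t)|\le(\lambda_--\sigma)\limsup_{t\to\infty}\Delta .
\]
Since $\sigma>0$, we conclude that $X(t)\to X_\infty$. The convergence to the fixed translate then follows from Theorem \ref{thm1}. \qed

\end{document}
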